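\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\K{\mathbb K}
\def\M{\widetilde M}
\def\G{\mathcal G}
\def\D{\mathcal D}
\def\Sj{\mathcal S}
\def\g{\mathfrak g}
\def\s{\mathfrak s}
\def\e{\varepsilon}
\def\om{\omega}
\def\rk{\operatorname{rk}}
\def\ad{\operatorname{ad}}
\def\osc{\operatorname{osc}}
\begin{document}

\title{Harmonic measure and local symmetry in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Sullivan's conjecture on harmonic measure for closed negatively curved $n$-manifolds whose ideal boundary has conformal dimension less than $2n-1$. For these manifolds, the equality $h=\ell v$ also characterizes locally symmetric metrics. This covers every negatively curved metric on a real, complex, quaternionic or Cayley hyperbolic manifold.
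\end{abstract}
\maketitle

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n$ with negative sectional curvature, $\M$ its universal cover and $\Gamma$ the deck group. Write $\ell$ and $h$ for the linear drift and the entropy of the Brownian motion generated by $\Delta$ on $\M$, and $v$ for the volume entropy. Then
$$\ell^2\;\leq\;h\;\leq\;\ell v.$$
The first inequality is due to Kaimanovich \cite{K1} and was extended to all regular covers of compact manifolds by Ledrappier \cite{L3}. In negative curvature it is an equality only for locally symmetric spaces (\cite{K1}, \cite{FL}, \cite{BFL}, \cite{BCG}). The second is due to Guivarc'h \cite{Gu}, and this paper concerns its equality case.

The boundary $\partial\M$ carries three natural measure classes:
\begin{itemize}
\item the harmonic class, given by the exit law of the Brownian motion;
\item the Patterson--Sullivan class;
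\item the visual class, given by Lebesgue measure on a unit tangent sphere.
\end{itemize}
The first two coincide exactly when $h=\ell v$ (\cite{L1}, \cite{K2}). Sullivan's conjecture (\cite{Su}; see \cite{L2} for a discussion), in its two usual forms, says that the harmonic class coincides with one of the others only if $M$ is locally symmetric. It holds for surfaces (\cite{Ka}, \cite{L1}). We prove:

\medskip
{\bf Theorem A.} {\it Assume that $n\geq3$ and that $\partial\M$ has conformal dimension less than $2n-1$. If $M$ is not locally symmetric, then the harmonic class is singular to both the visual class and the Patterson--Sullivan class, and $h<\ell v$.}
\medskip

The conformal dimension is the infimum of the dimensions of the Ahlfors regular metrics on $\partial\M$ which are quasisymmetric to a visual metric. It depends only on $\Gamma$, so the hypothesis places no pinching condition on the metric. A manifold with curvature in $[-4,-1]$ has a visual metric which is Ahlfors regular of dimension $v\leq2n-2$ (\cite{Bo}). Hence:

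\begin{cor}
Let $M$ be homotopy equivalent to a closed manifold of dimension at least $3$ with curvature in $[-4,-1]$, for instance to a locally symmetric space of negative curvature. A negatively curved metric on $M$ satisfies $h=\ell v$, or has absolutely continuous harmonic measure, if and only if it is locally symmetric.
\end{cor}

The hypothesis on the conformal dimension enters only through Section 2. We do not settle the conjecture without it. The comparison of the visual and Patterson--Sullivan classes is Katok's entropy conjecture, for which a proof was recently given in \cite{O}. For finitely supported random walks on Fuchsian groups, singularity of the hitting measure was recently proved in \cite{Be} and \cite{KT}.

Each of the three classes has a cross ratio, and we count the terms needed to expand it near a closed geodesic. For the harmonic class, an argument in the style of Colding--Minicozzi \cite{CM} and Li \cite{Li} bounds this number from above. For the other two classes the number is larger, provided the jets of horospheres satisfy no polynomial relation. The main step is Theorem B below: for any closed negatively curved manifold of dimension at least $3$, a single such relation forces local symmetry.

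Our plan for Theorem B owes much to \cite{O}. That paper uses polynomial relations between jets of leaves, their formal symmetry algebra, Cartan's classification, estimates by sampling on expanding leaves, and a contradiction drawn from rectangles at infinity. There, the entropy hypothesis supplies a trace identity which restricts the algebra. We have no such identity and must treat all transitive algebras. No result of \cite{O} is used.

Section 1 reduces Theorem A to two propositions and Theorem B. The propositions are proved in Sections 2 and 3, and Theorem B in Sections 4 to 7.

\section{The space of geodesics}

Put $d=n-1\geq2$ and fix $o\in\M$. Let $\G$ be the $2d$-dimensional manifold of oriented geodesics of $\M$. The Liouville form $\tau$ is a connection on the $\R$-bundle $S\M\to\G$, and its curvature $\om$ is symplectic. We write a geodesic as $(\xi,\eta)$, where $\xi$ is the forward endpoint. The stable leaves $\{\xi=\mathrm{const}\}$ and the unstable leaves $\{\eta=\mathrm{const}\}$ are smooth Lagrangians which vary continuously in the $C^\infty$ topology. Their tangent spaces are $E^s$ and $E^u$. The flip $\iota(\xi,\eta)=(\eta,\xi)$ exchanges them and reverses $\om$.

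The space $\G$ retracts onto the Lagrangian sphere $S_o\M$, so it is simply connected. The tangent bundle of this sphere projects isomorphically onto $E^s$ and onto $E^u$. Computing the holonomy of $\tau$ shows that a loop made of four paths in leaves, with corners in $\{\xi,\xi'\}\times\{\eta,\eta'\}$, encloses the area
\begin{equation}\label{area}
\pm2\big((\xi|\eta)+(\xi'|\eta')-(\xi|\eta')-(\xi'|\eta)\big),
\end{equation}
where $(\cdot|\cdot)$ is the Gromov product at $o$.

Let $\nu$ be one of the three measures based at $o$. There is a positive continuous function $\Theta$ on $\G$ such that $\Theta\,\nu\otimes\nu$ is $\Gamma$-invariant and ergodic (\cite{K2}, \cite{L2}). In the Patterson--Sullivan case, $\Theta=e^{2v(\xi|\eta)}$. In the harmonic case, $\Theta$ is the Na\"{\i}m kernel, and the Poisson kernels $k_\xi$ satisfy
$$\lim_{x\to\eta}k_\xi(x)/k_{\xi'}(x)\;=\;\Theta(\xi,\eta)/\Theta(\xi',\eta).$$
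In the visual case we write $\Theta_{\rm vis}$, and the invariant measure is $\om^d$. Its conditional measures $\Theta_{\rm vis}(\xi,\cdot)\nu$ and $\Theta_{\rm vis}(\cdot,\eta)\nu$ are smooth on the leaves and vary continuously in the $C^\infty$ topology (\cite{LMM}). Let $\Lambda^s,\Lambda^u$ be the $d$-vectors tangent to the leaves which have unit volume for these measures. Then
\begin{equation}\label{jac}
\Theta_{\rm vis}\cdot|\om^d(\Lambda^s\wedge\Lambda^u)|\quad\text{is constant,}
\end{equation}
because this function is continuous and $\Gamma$-invariant.

Fix $\gamma\in\Gamma\setminus\{1\}$, with attracting and repelling points $\gamma^+,\gamma^-$, and put $p=(\gamma^+,\gamma^-)$. Consider the cross ratios
$$c_m(\xi,\eta)\;=\;\frac{\Theta(\gamma^m\xi,\gamma^{-m}\eta)\,\Theta(\gamma^+,\gamma^-)}{\Theta(\gamma^m\xi,\gamma^-)\,\Theta(\gamma^+,\gamma^{-m}\eta)}.$$
Let $\rk(w)$ be the least integer $r$ such that, uniformly on some neighborhood of $p$, $c_m$ is a sum of $r$ products $f_m(\xi)g_m(\eta)$ up to an error $O(e^{-2wm})$. By ergodicity, two classes which are not mutually singular have proportional invariant measures. They then have the same cross ratios, and so the same function $\rk$.

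\begin{prop}\label{upper}
Let $\kappa\geq n$ be larger than the conformal dimension of $\partial\M$. After $\gamma$ is replaced by a power, the harmonic class satisfies $\rk(w)=O(w^{\kappa-1})$.
\end{prop}

Let $L$ be the unstable leaf of $p$, which $\gamma$ contracts to $p$. By the Birkhoff normal form, there are formal symplectic coordinates $(x,y)$ at $p$ in which $\gamma$ commutes with the dilations $(e^{t\chi_i}x_i,e^{-t\chi_i}y_i)$, $t\in\R$. Here $\chi_i>0$, and $t=1$ gives the hyperbolic part of $D_p\gamma$. This normal form $\gamma_0$ is a power series in $x$ whose coefficients are polynomials in $y$. If $\psi$ is a smooth symplectic chart with the given Taylor series, the jets of $\gamma_0^{-m}\psi\gamma^m$ along $L$ converge, because the error is flat at $p$ (Sternberg's argument \cite{St}). We obtain coordinates which are smooth along $L=\{x=0\}\simeq\R^d$, formal in $x$, and in which $\gamma=\gamma_0$. The same holds along the stable leaf $\{y=0\}$.

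The stable leaf of $\xi\neq\gamma^-$ and the unstable leaf of $\eta\neq\gamma^+$ now have formal equations
$$y=dS_\xi(x),\quad S_\xi=\sum_{|\alpha|\geq1}s_\alpha x^\alpha;\qquad x=dT_\eta(y),\quad T_\eta=\sum_{|\beta|\geq1}t_\beta y^\beta.$$
Give $s_\alpha$ and $t_\alpha$ the \emph{weight} $\alpha\cdot\chi$. Let $J_k$ be the space of polynomials in $d$ variables of degree at most $k$ without constant term. Let $X_k$ and $Y_k$ be the Zariski closures in $J_k$ of the truncations of the $S_\xi$ and of the $T_\eta$.

The map $\gamma$ acts on the $s_\alpha$ by a weight-preserving polynomial automorphism. Its eigenvalues on polynomials of weight $w$ have modulus $e^{-w}$. Hence the ideal of $X_k$ is graded, and the points $\xi$ in any neighborhood of $\gamma^+$ already give a Zariski dense subset of $X_k$. The same holds for $\gamma^{-1}$ and $Y_k$, since the flip identifies $Y_k(\gamma)$ with $X_k(\gamma^{-1})$.

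\begin{prop}\label{lower}
Assume that $X_k=Y_k=J_k$ for all $k$. Then the visual and Patterson--Sullivan classes satisfy $\rk(w)\geq cw^{2d}$ for some $c>0$ and all large $w$.
\end{prop}

{\bf Theorem B.} {\it Let $M$ be a closed negatively curved manifold of dimension at least $3$. If $X_k\neq J_k$ for some $\gamma$ and some $k$, then $M$ is locally symmetric.}
\medskip

Theorem A follows from these three statements, since its hypothesis allows us to take $\kappa-1<2d$.

\section{Proof of Proposition \ref{upper}}

Equip $\partial\M$ with an Ahlfors regular metric of dimension $Q<\kappa$, quasisymmetric to a visual metric. For $x\in\M$, let $C(x)$ be the set of $z\in\M\cup\partial\M$ such that $[o,z]$ meets $B(x,1)$. Let $\delta(x)$ be the diameter of $C(x)\cap\partial\M$. As in \cite{BP}, quasisymmetry shows that $\delta$ changes by a bounded factor over unit distances and decays at a uniform exponential rate along rays from $o$. Regularity bounds the integrals of $\delta^Q$ over the annuli $\{j\leq d(o,x)\leq j+1\}$. Thus $\delta\in L^\kappa(\M)$.

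Take a Lipschitz function on $\partial\M$ equal to $0$ near $\gamma^-$ and to $2$ near $\gamma^+$. Assign to each point $x$ of a net in $\M$ one of its values on $C(x)\cap\partial\M$, and interpolate with a partition of unity. This gives a continuous extension $\varphi$ with $|\nabla\varphi|\leq C\delta$ and $\osc_{C(x)}\varphi\leq C\delta(x)$. Put $\Omega_t=\{\varphi<t\}$. Replace $\gamma$ by a power so that $\varphi=0$ on $\gamma^{-1}\Omega_1$.

Let $k=k_{\gamma^+}$, and let $\mathcal H$ be the Banach space of bounded functions $u$ on $\Omega_1\cap\M$ such that $ku$ is harmonic. Since $k$ vanishes at infinity away from $\gamma^+$, the maximum principle bounds $|u|$ on $\Omega_t$ by its supremum on $\{\varphi=t\}\cap\M$, for $t<1$. The boundary Harnack inequality (\cite{AS}, \cite{An}) gives
\begin{equation}\label{harnack}
\osc_{C(x')}u\;\leq\;Ce^{-c\,d(x,x')}\sup_{C(x)}|u|\qquad\text{if }x\in[o,x']\text{ and }C(x)\subset\Omega_1.
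\end{equation}
So $u$ extends continuously to $\Omega_1$, and $Ru=u\circ\gamma^{-1}$ defines a compact operator on $\mathcal H$. For $(\xi,\eta)$ near $p$, the function $u_\xi=k_\xi/k$ lies in $\mathcal H$ and
$$c_m(\xi,\eta)=(R^{2m}u_\xi)(\eta)/u_\xi(\gamma^-).$$
It therefore suffices to show the following. For large $N$, the sum $E$ of the generalized eigenspaces of $R$ with eigenvalues of modulus greater than $2^{-(N-1)/2}$ has dimension $D=O(N^{\kappa-1})$.

We first cover $\M$ by $O(N^\kappa)$ sets $O$. Each lies in a set $O'$ such that $\osc_{O'}\varphi<1/N$ and
$$\osc_Ou\leq\tfrac1{16}\sup_{O'}|u|\qquad\text{for }u\in\mathcal H,\text{ whenever }O'\subset\Omega_1.$$
Fix a small $\e>0$. On $\{\delta\geq\e/N\}$, use balls whose radius is a small multiple of $1/(N\delta)$, together with the interior gradient estimate. Since $\kappa\geq n$, at most $C\int(N\delta)^\kappa$ balls are needed. For the rest of $\M$, use the sets $C(x')$, where $x'$ runs over a net of $\{\delta=\e/N\}$, together with \eqref{harnack}. This net also has $O(N^\kappa)$ points.

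Each $O$ meets at most one of the level sets $\{\varphi=l/N\}$, $0<l<N$. So at least half of these level sets meet at most $C_1N^{\kappa-1}$ sets $O$. Suppose that $D\geq2C_1N^{\kappa-1}$. Let $B_l\subset E$ be the unit ball of the supremum norm on $\Omega_{l/N}$; this is a norm because $R$ is invertible on $E$. We have $B_l\supset B_{l+1}$ and $RB_1\subset B_N$.

For a level $l$ as above, impose that $u$ vanish at one point of each $O$ meeting it. This defines a subspace $E'\subset E$ of dimension at least $D/2$ with $B_l\supset16(B_{l+1}\cap E')$. By convexity, $B_l\supset\frac12B_{l+1}+8(B_{l+1}\cap E')$. Among the sections of $B_{l+1}$ parallel to $E'$, the central one has the largest volume. Fubini's theorem then gives $\operatorname{vol}B_l\geq2^D\operatorname{vol}B_{l+1}$. Hence $|\det R|_E|\leq2^{-D(N-1)/2}$, contrary to the definition of $E$. \qed

\section{Proof of Proposition \ref{lower}}

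Consider two leaves $y=dS(x)$ and $x=dT(y)$ close to the axes, meeting at $(x,y)$. In the visual case, write their conditional measures as multiples of $a(x)dx$ and $b(y)dy$, with $a(0)=b(0)=1$. By \eqref{area} and \eqref{jac}, the cross ratio is
$$\mathcal K=e^{\pm v(S(x)+T(y)-x\cdot y)}\qquad\text{or}\qquad\mathcal K=\frac{a(x)\,b(y)}{\det(1-S''(x)T''(y))}$$
in the Patterson--Sullivan and visual cases respectively. This holds up to factors which depend on one leaf only and are bounded above and below. Such factors do not affect $\rk$.

In the visual case, add the Taylor coefficients $a_\alpha,b_\alpha$ to the variables, with weight $\alpha\cdot\chi$. The action of $\gamma$ is still polynomial and graded. The kernel $\mathcal K$ is invariant under the dilations, so its Taylor series is $\sum\mathcal K_w$, where $\mathcal K_w$ has weight $w$ in each of the two groups of variables. Let $D(w)$ be the rank of $\sum_{w'\leq w}\mathcal K_{w'}$, restricted to the jets of actual leaves.

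The leaves of $\gamma^m\xi$ and $\gamma^{-m}\eta$ are uniformly smooth and meet exponentially close to $p$. By Taylor's formula, this truncated sum approximates $\mathcal K$ on them up to $O(e^{-2(w+\e)m})$, for some $\e>0$. On suitable finite sets of points $\xi,\eta$, as close to $\gamma^\pm$ as we like, the truncated sum is a matrix with $D(w)$ singular values at least $e^{-2wm-o(m)}$. This follows from the moduli of the eigenvalues of $\gamma$. Hence $\rk(w+1)\geq D(w)$.

In the Patterson--Sullivan case, put $a=e^{\pm vS}$. In both cases, let $\mu_{\alpha\beta}$ be the coefficient of $x^\alpha$ in $a(x)\,dS(x)^\beta$. It has weight $(\alpha+\beta)\cdot\chi$, so at least $cw^{2d}$ of these functions have weight at most $w$. We claim that they satisfy only $O(w^d)$ independent linear relations on actual leaves.

Truncate $(S,a)$ at a high order. The Zariski closure of the actual pairs dominates $J_k$, so its projection to $J_k$ is a submersion at some point $(S_0,a_0)$. Write a relation as
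$$\sum_\beta\psi_\beta\big(a\,(dS-dS_0)^\beta\big)=0,$$
where the $\psi_\beta$ are linear forms on jets of order $O(w)$. Suppose that $\psi_\beta=0$ for $|\beta|<j$, where $j\geq2$. Taking $S=S_0+\e f$ and letting $\e\to0$ gives $\sum_{|\beta|=j}\psi_\beta(a_0\,df^\beta)=0$ for every $f$. The symmetric products $df_1\cdots df_j$ span all symmetric $j$-tensors with polynomial coefficients, because
$$2g\,df_1df_2=d(gf_1)\,df_2+d(gf_2)\,df_1-dg\,d(f_1f_2).$$
By polarization, $\psi_\beta=0$ for $|\beta|=j$. So a relation is determined by the $\psi_\beta$ with $|\beta|\leq1$, which proves the claim.

In the visual case, the Lagrange--Good inversion formula reads $\mathcal K=\sum\mu_{\alpha\beta}\mu'_{\beta\alpha}$, where $\mu'$ is defined in the same way from $(T,b)$. Applying the claim to both factors gives $D(w)\geq cw^{2d}-O(w^d)$.

In the Patterson--Sullivan case we may give $T$ arbitrary values, because $Y_k=J_k$. For $T=t\cdot y+\e y^\beta$ we find
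$$\mathcal K=a(t)\big(1\pm\e v\,dS(t)^\beta\big)+O(\e^2).$$
So every $\mu_{\alpha\beta}$ is a multiple of a Taylor coefficient of $\mathcal K$ with respect to $T$, and the same bound follows. \qed

\section{The symmetry algebra}

From now on we assume that $X_k\neq J_k$. If $g\in\Gamma$ does not fix $\gamma^-$, the diffeomorphism $\Phi=\iota g^{-1}$ of $\G$ sends the point $(g\gamma^-,\gamma^-)$ of $L$ to the point $(g^{-1}\gamma^-,\gamma^-)$ of $L$. We call $\Phi$ a \emph{transition}, and these two points its source and target, or its \emph{ends}. A transition reverses $\om$ and exchanges the two foliations. Its inverse is a transition. The pairs of ends are dense in $L\times L$, because axes are dense in $\G$.

\begin{prop}\label{alg}
There are a point $z_*\in L\setminus\{p\}$, a closed Lie algebra $\g$ of formal symplectic vector fields at $z_*$, and a group $H$ of formal diffeomorphisms which fix $z_*$, preserve $\pm\om$ and normalize $\g$, with the following properties.
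\begin{enumerate}
\item[(a)] The algebra $\g$ is transitive, and it does not contain all formal symplectic fields.
\item[(b)] The linear parts of $H$ form a Lie group with finitely many components, whose Lie algebra lies in the linear isotropy of $\g$. One of them exchanges $E^s$ and $E^u$. Another preserves both, contracting $E^s$ and expanding $E^u$.
\item[(c)] Let $A$ be a formal tensor, connection or distribution invariant under $\g$ and $H$, and let $m\geq0$. There are a neighborhood $U$ of $z_*$ in $L$ and a smooth field near $U$ whose $m$-jets on $U$ are preserved by all transitions with both ends in $U$. Each of these jets is the image of that of $A$ under a symplectic jet respecting $E^s$ and $E^u$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $S_y$ for the series of the stable leaf through $(0,y)$. Take a countable base of $L$, and a countable field $\F\subset\R$ over which all $Y_l$, all $X_l$, and the Zariski closures of the jets over each basic open set are defined. By Baire's theorem there is $z_*=(0,y_*)$ with the following property: if $P\in\F[s]$ vanishes at $S_*=S_{y_*}$, then $P(S_y)=0$ for $y$ near $y_*$. These $P$ form a prime ideal $\mathfrak p$, which defines irreducible varieties $X_l^*\subset X_l$. The point $S_*$ is generic over $\F$ in $X^*_l$, hence smooth. The $S_y$ with $y$ in any small neighborhood of $y_*$ are Zariski dense in $X_l^*$. The coordinates of $y_*$ are algebraically independent over $\F$.

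\smallskip
\emph{Step 1: transport of relations.} Let $\widehat R$ be the completion, with respect to weight, of the ring of polynomials in the $t_\beta$ modulo those which vanish on all $T_\eta$. Regard $x=dT(y)$ as a deformation of $L$ over $\widehat R$. It is polynomial in $y$ in each weight, so it is defined along all of $L$. If $\Phi$ is a transition from $y$ to $y'$, its preimage $\Phi^{-1}T$ is a deformation of $S_y$. For $P\in\mathfrak p$ and $y$ close enough to $y_*$, we claim that
\begin{equation}\label{transport}
P(\Phi^{-1}T)=0\quad\text{in }\widehat R.
\end{equation}

As $m\to\infty$, the series $T_{\gamma^{-2m}\eta}$ is an asymptotic expansion of the actual unstable leaf near $(0,y')$, with all derivatives. Indeed, $\gamma^m$ moves this piece of leaf exponentially close to $p$, where Taylor's formula applies. The intermediate images stay exponentially close to $L$, where $\gamma$ agrees with $\gamma_0$ to infinite order. Now $\Phi^{-1}$ maps this leaf to an actual stable leaf, on which $P$ vanishes. If $Q_w$ is the component of weight $w$ of $P(\Phi^{-1}T)$, then $Q_w(T_{\gamma^{-2m}\eta})$ is an exponential polynomial in $m$ whose bases have modulus $e^{-2w}$. By uniqueness of asymptotic expansions each of them vanishes, which proves \eqref{transport}.

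We thus have a homomorphism
\begin{equation}\label{hom}
\widehat{\mathcal O}_{X_l^*,S_y}\longrightarrow\widehat R.
\end{equation}
Its image contains the derivatives $\partial^\beta T$, $1\leq|\beta|\leq l$, evaluated at the intersection with $\Phi(L)$. Their terms of lowest weight are $\beta!\,t_\beta$. Comparing Hilbert functions, the image has Krull dimension at least $\dim Y_l$. So $\dim Y_l\leq\dim X_l^*\leq\dim X_l$. The same argument for $\gamma^{-1}$ shows that these dimensions are equal. It follows that \eqref{hom} is injective whenever $S_y$ is a smooth point of $X^*_l$.

\smallskip
\emph{Step 2: two ideals.} Let $\mathcal J\to\G$ be the bundle of $(k-1)$-jets of Lagrangians. Let $S$ be a series over an extension of $\F$ whose ideal of relations is $\mathfrak p$, and let $y=dS(0)$. We define two ideals of formal functions on $\mathcal J$, at two points above $(0,y)$.
\begin{itemize}
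\item At the jet of $S$, the ideal $I^s(S)$ consists of the functions whose total $x$-derivatives of all orders, restricted to $x=0$, vanish on the varieties $X_l^*$.
\item At the jet of $L$, the ideal $I^u(y)$ consists of the functions which vanish identically on the jets of the deformation $x=dT$ over $\widehat R$.
\end{itemize}
These are linear conditions over $\F(S)$, each involving finitely many Taylor coefficients. Let $\Sigma_r(S)$ be the unordered pair formed by the two base jets, each with its ideal modulo the $r$-th power of the maximal ideal $\mathfrak m$. Then $\Sigma_r$ is a rational map on some $X_l^*$, regular at $S_*$.

The conditions themselves are defined over $\F$. So both ideals are stable under the $\F$-derivations of $\F(S)$, extended so as to kill the coordinates of $\mathcal J$. In other words, moving $S$ infinitesimally only re-expands the same ideals at new base points.

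We claim that $\Phi\,\Sigma_r(S_y)=\Sigma_r(S_{y'})$ for all transitions with both ends close enough to $y_*$. Otherwise, take a sequence of exceptions whose ends tend to $y_*$. It defines a formal map $\Phi$, and series $S,S'$, over an ultrapower $\K$ of $\R$. Both $S$ and $S'$ have ideal of relations $\mathfrak p$. The identities \eqref{transport} are algebraic over $\F$ in the coefficients of $\Phi$, so they hold over $\K$. As before, \eqref{hom} is injective, now for every $l$. This says exactly that $\Phi$ carries $I^s(S)$ to $I^u(y')$. The same applies to $\Phi^{-1}$, which contradicts the choice of the sequence.

The ideals are not zero. Take any such $\Phi$ over $\K$. Since the coordinates of $y'$ are algebraically independent, the inclusion $\F(\Phi)\subset\K$ lifts to a homomorphism into $\K[[\sigma_1,\dots,\sigma_d]]$ sending $y'$ to $y'+\sigma$. This gives a family $\Phi_\sigma$ which satisfies \eqref{transport}. The transversals $\Phi_\sigma(L)$ foliate the formal neighborhood of $(0,y')$. Take $P\neq0$ vanishing on $X_k$. The function equal to $P\circ\Phi_\sigma^{-1}$ above $\Phi_\sigma(L)$ is a nonzero element of $I^u(y')$.

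\smallskip
\emph{Step 3: homogeneity.} This step follows the idea of Gromov's open-dense theorem \cite{Gr}. Translate all base points to the origin, and let the jets of maps preserving $\pm\om$ act. The pairs $(S,S')$ for which $\Sigma_r(S)$ and $\Sigma_r(S')$ lie in the same complex orbit form a constructible set defined over $\F$. By Step 2 it is Zariski dense in $X_l^*\times X_l^*$. So $\Sigma_r$ maps a neighborhood of $S_*$ in the real manifold $X_l^*$ into one real orbit. We can thus choose symplectic jets $g(S)$ from $z_*$ to $(0,y)$, depending smoothly on $S$, with $g(S_*)=1$ and $g(S)\Sigma_r(S_*)=\Sigma_r(S)$.

Let $H_r$ be the stabilizer of $\Sigma_r(S_*)$. Let $\g_r$ be the space of formal symplectic fields whose prolongations map each of the two ideals $I$ into $I+\mathfrak m^r$. Put $H=\bigcap H_r$ and $\g=\bigcap\g_r$. In jets of a fixed order, the images of the $\g_r$ are decreasing vector spaces, and those of the $H_r$ are decreasing Lie groups with finitely many components. They stabilize, and the stable values are the images of $\g$ and $H$.

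By the stability under derivations, $g^{-1}dg$ takes its values in $\g_{r-1}$. So the values of $\g$ at $z_*$ contain $E^u$. For a transition with ends near $y_*$, the jet $g(S_{y'})^{-1}\Phi\,g(S_y)$ lies in $H_r$ and exchanges $E^s$ and $E^u$. Hence $\g$ is transitive. It is not the full algebra, which is transitive on $\mathcal J$ and so preserves no proper nonzero ideal. Composing the jet given by a very long element of $\Gamma$ with the inverse of a fixed one gives the last element required in (b).

For (c), take $r$ large and consider the jets $g(S)_*A$. Since $g^{-1}dg\in\g_{r-1}$, they are constant on the fibers of the submersion $X_l^*\to L$, and they are holonomic along $L$. So they are the jets of a smooth field. Invariance under transitions follows from invariance under $H_r$.
\end{proof}

\section{Sampling on horospheres}

Number the horospheres centered at $\gamma^-$ outwards, at unit distance from each other. Let $L_j$ be $L$ with the metric of the $j$-th horosphere. The geodesics which cross this horosphere outwards, at an angle less than $\pi/4$ from the normal, form a neighborhood $\Sj_j$ of $L$ in $\G$. We view it as a disc bundle in $T^*L_j$. These spaces have uniformly bounded geometry. Near $L$, the identity maps between $\Sj_j$ and $\Sj_{j+1}$ are uniformly smooth. Fix $c>0$ such that lengths in $L_{j+1}$ are at least $e^c$ times those in $L_j$.

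Let $U'\subset L$ be open and nonempty, and let $\e>0$. The strong stable foliation of $SM$ is minimal. So a fixed backward image, under the geodesic flow, of a weak stable disc above $\iota U'$ meets every strong unstable ball of radius $\e$. Consequently, every $\e$-ball of $L_j$ contains the source of a transition with target in $U'$ which, as a map from $\Sj_j$ to $\Sj_0$, has bounded derivatives, as does its inverse. The bounds do not depend on $j$ or on the ball. We call these sources \emph{samples at time $j$}.

\begin{lem}\label{sample}
Let $u_j$ be smooth sections, over an open set $U\subset L$, of vector bundles of bounded geometry on $L_j$, and let $a\in\R$. Assume that $u_{j+1}=A_ju_j+f_j$, where the bundle maps $A_j$ and the sections $e^{aj}f_j$ are uniformly bounded in every $C^k(L_j)$. Assume that, for each $\e>0$, we have $|u_j|\leq C_\e e^{-aj}$ at some point of every $\e$-ball of $L_j$ contained in $U$. Then $\|u_j\|_{C^k(L_j)}=O(e^{-aj})$ on compact subsets of $U$, for every $k$.
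\end{lem}

\begin{proof}
After multiplying by a fixed cutoff, we may assume that the sections have compact support in $U$. Passing from $L_j$ to $L_{j+1}$ contracts derivatives of order $k$ by $e^{-ck}$, modulo derivatives of lower order. Take $k$ large, and then $l$ large. By interpolation,
$$\|u_{j+l}\|_{C^k}\leq\tfrac12e^{-al}\|u_j\|_{C^k}+C\|u_j\|_{C^0}+Ce^{-aj}.$$
For large $j$ we also have $\|u_j\|_{C^0}\leq\e\|u_j\|_{C^1}+C_\e e^{-aj}$. Take $\e$ small and iterate.
\end{proof}

\begin{prop}\label{extend}
Let $A$ be a formal tensor or connection invariant under $\g$ and $H$, and let $m\geq0$. There is a smooth field on $\G$, invariant under $\Gamma$ and $\iota$, whose $m$-jet at a dense set of points is equivalent to that of $A$. The equivalences respect $\om$, $E^s$ and $E^u$.
\end{prop}

\begin{proof}
Apply Proposition \ref{alg}(c), with $U$ disjoint from its translates by nonzero powers of $\gamma$. The $m$-jets form a section $u$, over $U$, of a natural vector bundle. For a connection, embed the affine bundle in a vector bundle. The section $u$ is bounded at samples. By Lemma \ref{sample} with $a=0$, it is uniformly smooth on every $L_j$, after $U$ is shrunk.

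In $SM$, we thus have a uniformly smooth section on a dense family of weak unstable plaques. The flip gives one on a dense family of weak stable plaques. The two agree where the plaques meet, because these intersections correspond to transitions. By the local product structure, $u$ is Lipschitz on the union of the plaques. So it extends to an invariant section which is uniformly smooth along both foliations. By Journ\'e's lemma \cite{J} it is smooth. It is holonomic along both foliations, so it is the jet of a smooth field.
\end{proof}

We shall also use this for a finite set $\{A_i\}$ of $\g$-invariant tensors permuted by $H$, by applying it to the product $\prod(1+A_i)$ in the symmetric algebra. The $A_i$ will be complementary projections, or two opposite endomorphisms with a nonzero eigenvalue. They then remain distinct in the limit. Since $\G$ is simply connected, they extend to smooth tensors permuted by $\Gamma$ and $\iota$.

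\section{Isotropic foliations}

\begin{prop}\label{iso}
There is no nonzero isotropic formal distribution $\D$ at $z_*$ which is invariant under $\g$ and $H$ and whose symplectic orthogonal $\D^\perp$ is integrable.
\end{prop}

\begin{proof}
Suppose that $\D$ exists. By Proposition \ref{alg}(b), it is the sum of $\D^s=\D\cap E^s$ and $\D^u=\D\cap E^u$, and these have the same dimension $r\geq1$. We shall construct an actual isotropic leaf which contains complete stable affine subspaces, and contradict \eqref{area}. We use three large integers $K,N,m$, chosen in this order. The exponents $C_0,C_1$ below do not depend on $N$ or $m$.

\smallskip
\emph{Step 1: a chart.} Apply Proposition \ref{alg}(c) at a high order. Near a neighborhood $U$ of $z_*$ in $L$ there is a chart $\Psi=(b,\zeta,q)$, with $b=(b_+,b_-)$ and $q=(q_+,q_-)$ in $\R^r\times\R^r$ and $\zeta=(\zeta_+,\zeta_-)$, such that
$$\om=db\wedge dq+d\zeta_+\wedge d\zeta_-,\qquad L=\{b_-=0,\ \zeta_-=0,\ q_+=0\},$$
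and such that $\D$ is spanned by the $\partial_q$ to order $m$ along $U$. To obtain it, construct commuting first integrals $b$ of $\D^\perp$ by successive flows, each tangent or transverse to $L$. These trajectories stay at a distance from $L$ comparable to that of their endpoints, so integrability to high order along $L$ suffices. Complete $b$ to Darboux coordinates, and straighten $L$ with a generating function of $(b_+,\zeta_+)$.

A map which preserves $\pm\om$ and the span of the $\partial_q$ has the form
\begin{equation}\label{affine}
(b,\zeta,q)\longmapsto\big(B(b),\ Z(b,\zeta),\ \pm{}^tDB(b)^{-1}q+Q(b,\zeta)\big).
\end{equation}
Every transition with both ends in $U$ has this form to order $m$ at its source. Give $\partial_b,\partial_\zeta,\partial_q$ the degrees $1,0,-1$, and write $[\Lambda]$ for the class of a $d$-vector modulo terms of negative degree. With $\theta=D\Psi$, we claim that at every point of $U$,
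\begin{equation}\label{parallel}
\D=\D^s\oplus\D^u,\qquad\partial_{\D^s}[\theta\Lambda^s]=0,\qquad\partial_{\D^u}[\theta\Lambda^u]=0.
\end{equation}
The first identity is part of Proposition \ref{alg}(c). It implies that $\theta\Lambda^s$ and $\theta\Lambda^u$ have no terms of positive degree. The differential of \eqref{affine} is triangular, with diagonal blocks independent of $q$. So such maps preserve \eqref{parallel}, and transitions exchange the two derivatives.

Since $L$ is linear in the chart, $\partial_V[\theta\Lambda^u]=\sigma(V)[\theta\Lambda^u]$ for a continuous form $\sigma$ on $\D^u$. The image of $\sigma$ at the target of a sample at time $j$ is $O(e^{-cj})$. These targets are dense, so the second identity holds by continuity. Applying transitions again gives the third.

\smallskip
\emph{Step 2: Taylor coefficients.} For small $a\in\R^r$, let $L^0_a$ be the translate of $L$ by $a$ in the coordinate $q_+$. In $\Sj_j$ it is the graph of a $1$-form on $L_j$. By Lemma \ref{sample}, the $2$-jet of $\Psi$ along $L$, measured in $\Sj_j$, is $O(e^{(C_0-1)j})$ in every $C^k(L_j)$, for a suitable $C_0$. Let $u_j(a)$ be the section over $L_j$ consisting of this $1$-form and of the values of $e^{-C_0j}(\Psi,D\Psi)$ on its graph. Let $u_{j,\alpha}$ be its Taylor coefficients at $a=0$. We claim that, after shrinking $U$,
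\begin{equation}\label{coeff}
\|u_{j,\alpha}\|_{C^k(L_j)}=O(e^{-c|\alpha|j})\qquad\text{for }|\alpha|\leq N\text{ and all }k.
\end{equation}

First consider a sample at time $j$, with transition $\Phi$. The chart $\Psi'=\Psi\circ\Phi=(b',\zeta',q')$ is uniformly smooth in $\Sj_j$. Only jets at the sample are involved, so we may use \eqref{affine}. In this chart $L^0_a$ is obtained by translating $q'$ by $\pm d(a\cdot b_+)$, where $b_+$ is regarded as a function of $b'$. Translations conormal to $b'(L)$ preserve $L$. So only the restriction of $db_+$ to $L$ matters, and this restriction is $O(e^{-cj})$ with all its derivatives in $L_j$.

Thus $L_a^0$ has a parametrization $y\mapsto y+V(y)a$, where $V$ points in the $q'$ directions and is $O(e^{-cj})$ with its derivatives. By \eqref{affine}, $\Psi$ and $D\Psi$ are affine in $a$ in this parametrization. Their coefficients are given by $V$ and the $2$-jet of $\Psi$ along $L$. Hence $|u_{j,\alpha}|=O(e^{-c|\alpha|j})$ at samples.

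The change from $\Sj_j$ to $\Sj_{j+1}$ gives $u_{j+1,\alpha}=A_ju_{j,\alpha}+f_{j,\alpha}$. Here $A_j$ is a uniformly smooth bundle map. The term $f_{j,\alpha}$ is a polynomial, of total order $|\alpha|$, in the coefficients of lower order and their derivatives. So \eqref{coeff} follows from Lemma \ref{sample} by induction on $|\alpha|$.

\smallskip
\emph{Step 3: passage to the limit.} Put $P_j(a)=\sum_{|\alpha|\leq N}u_{j,\alpha}a^\alpha$. For $|a|\leq R$, use $C^K$ norms in the variables $(y,a/R)\in L_j\times\R^r$. Consider large times $j$ with $Re^{-cj}\leq\delta$, where $\delta>0$ is small and depends on $N$. The graph of $P_{j+1}$, read at time $j$, differs from $P_j$ by $O((Re^{-cj})^{N+1})$. Reading a graph one step earlier multiplies its distance to $P_{j+1}$ by at most a constant $C_K$, which is independent of $N$. Take $N$ with $C_Ke^{-cN}<1/2$.

By backward induction, for every $T\geq j$ the graph of $P_T$, read at time $j$, is within $O((Re^{-cj})^{N+1})$ of $P_j$. The same geometric estimate for successive differences shows that these graphs converge in $C^{K-1}$ as $T\to\infty$. The domain loses a summable amount at each step, which we absorb by shrinking $U$.

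We obtain submanifolds $L_a\subset\G$ for all $a\in\R^r$. They form a $C^{K-1}$ manifold $\Sigma$, which carries a map $\Psi$ to $\R^{2d}$ and a trivialization $\theta$ of $T\G$. The following hold for $P_T$ up to $O(e^{C_1T-cNT})$, and so they hold exactly on $\Sigma$:
$$\theta\text{ is symplectic},\qquad\theta|_{T\Sigma}=d\Psi,\qquad b_-=0,\quad\zeta_-=0,\quad q_+=a.$$
In particular, $(b_+,\zeta_+,q)$ are local coordinates on $\Sigma$. In $\Sj_j$, for large $j$, $L_a$ is $C^1$-close to $L$. So it meets the local stable leaf of each $y\in U$ in one point $z(y,a)$. This identifies $\Sigma$ topologically with $U\times\R^r$.

Define $\D$ on $\Sigma$ as the span of the $\theta^{-1}\partial_q$. We claim that \eqref{parallel} holds on $\Sigma$. Fix $a$, and let $y$ be a sample at time $T$, with chart $\Psi'$ as above. By \eqref{affine}, to order $N-2$ at $(y,0)$, the matrix $\theta\circ(D\Psi')^{-1}$ is triangular and its diagonal blocks are constant along $\D$. Apply Taylor's formula to $P_T$ in the variables $(y,e^{-cT}a)$, using \eqref{coeff}. It shows that the same holds at $z(y,a)$ up to $O(e^{C_1T-cNT})$. This point lies on $\Phi^{-1}U$, where \eqref{parallel} holds for $D\Psi'$. Returning to a fixed metric costs an exponential factor independent of $N$, so the error in \eqref{parallel} tends to $0$. Samples become dense as $T\to\infty$, and the claim follows by continuity.

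\smallskip
\emph{Step 4: stable lines are unbounded.} Fix $y_0=(\xi_0,\gamma^-)\in U$ and a unit vector $a_0\in\R^r$. Suppose that the curve $s\mapsto z(y_0,sa_0)$ stays in a compact part of its stable leaf. Take $j$ large and $R=\delta e^{cj}$. Let $f_i$ be the curve $s\mapsto z(y_0,Rsa_0)$, $|s|\leq1$, read in a chart of the stable horosphere at time $i$ centered at $y_0$. Then $\|f_i\|_{C^0}=O(e^{-ci})$ for $i\geq i_0$, and $\|f_j\|_{C^{K-1}}=O(1)$ by Step 3.

Moser's composition estimate gives
$$\|f_i\|_{C^{K-1}}\leq(A+C_Ke^{-ci})\,\|f_{i+1}\|_{C^{K-1}},$$
where $A$ depends only on $M$. So $\|f_{i_0}\|_{C^{K-1}}=O(A^j)$, and interpolation gives $|f_{i_0}'(0)|=O(A^{j/(K-1)})$. But $|f'_{i_0}(0)|$ is a positive multiple of $e^{cj}$. This is impossible once $K-1>(\log A)/c$.

\smallskip
\emph{Step 5: the contradiction.} Let $F\subset U$ be a small ball about $y_0$ in the level set of $(b_+,\zeta_+)$. Each $\{y\}\times\R^r$ is tangent to $\D^s$. So $\mathcal L=F\times\R^r\subset\Sigma$ is a contractible isotropic manifold tangent to $\D$, with local coordinates $q$. By \eqref{parallel}, $[\theta\Lambda^s]$ and $\theta\D^s$ depend only on $y$, and
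\begin{equation}\label{plane}
q(y,a)-q(y,0)\in\theta\D^s(y).
\end{equation}

By Step 4, we can choose a point $(\xi_0,\eta)$ of $\{y_0\}\times\R^r$ with $\eta$ as close to $\xi_0$ as we like. Let $q_0$ be its coordinate, and take $V\neq0$ in $\theta\D^u$ at this point. Lift the ray $q_0+sV$ to $\mathcal L$ on a maximal interval. By \eqref{parallel}, $\theta\D^u$ is constant along curves tangent to $\D^u$. Peano's theorem, applied to the orthogonal projection of $V$ on $\theta\D^u$, then shows that the lift is tangent to $\D^u$. So it has the form $(\xi_s,\eta)$, with $y_s=(\xi_s,\gamma^-)\in F$.

The loop with corners in $\{\xi_0,\xi_s\}\times\{\gamma^-,\eta\}$ lies in $\mathcal L$, so it has zero area. By \eqref{area}, $(\xi_s|\eta)=(\xi_0|\eta)+O(1)$, with a constant independent of $\eta$. Therefore $y_s$ stays in a compact subset of $F$, and $(\xi_s,\eta)$ stays in a compact subset of $\G$.

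By \eqref{jac}, $|\theta\Lambda^s\wedge\theta\Lambda^u|$ is then bounded below. It depends only on $[\theta\Lambda^s]$, which is bounded, and on $[\theta\Lambda^u]$, which is constant. It is the product of three determinants, taken in $\D$, $\D^\perp/\D$ and $T\G/\D^\perp$. So the angle between $\theta\D^s(y_s)$ and the fixed space $\theta\D^u$ is bounded below. By \eqref{plane}, $s$ is bounded. The lift thus stays in a compact subset of $\mathcal L$ for a bounded time, which contradicts maximality.
\end{proof}

\section{Proof of Theorem B}

If $n=3$ and $E^s,E^u$ carry invariant continuous conformal structures, then $M$ has constant curvature (\cite{Kan}, \cite{Y}). We exclude this case from now on. By Proposition \ref{alg}(b), a $\g$-invariant distribution is the sum of its intersections with $E^s$ and $E^u$, and a $\g$-invariant endomorphism preserves both. Write $\g_0$ for the isotropy subalgebra of $\g$. Evaluation of $\om$ at $z_*$ is a $2$-cocycle on $\g$ with kernel $\g_0$.

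\begin{lem}\label{stokes}
Let $n\geq4$. Let $\om'=\om(A\cdot,\cdot)$ be a smooth closed $2$-form on $\G$, invariant under a subgroup of finite index in $\Gamma$, with $\iota^*\om'=-\om'$. Then $A$ has a single eigenvalue, which is real.
\end{lem}

\begin{proof}
View $\om'$ on $SM'$, for a finite cover $M'$. Since $d\geq3$, $H^2(SM';\R)$ comes from $M'$, so the flip acts trivially on it. Hence $\om'=d\beta$. By topological transitivity, $\om'^k\wedge\om^{d-k}=c_k\om^d$ with $c_k$ constant. Stokes' formula gives $c_{k+1}\int\tau\wedge\om^d=c_k\int\beta\wedge\om^d$. So $c_k=c_1^k$, and $(\om'-t\om)^d=(c_1-t)^d\om^d$.
\end{proof}

\begin{lem}\label{ideal}
There is no nontrivial $\om$-orthogonal decomposition of the formal tangent bundle into $\g$-invariant distributions $\mathcal F_i$, permuted by $H$, with all $\mathcal F_i$ and $\mathcal F_i^\perp$ integrable. Every nonzero $H$-invariant ideal of $\g$ is transitive.
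\end{lem}

\begin{proof}
The projections $P_i$ of such a decomposition extend to $\G$, and the forms $\om(P_i\cdot,\cdot)$ are closed. The $P_i$ split $E^s$, hence the tangent bundle of $S^d$. Its Euler class therefore vanishes, and $d$ is odd. The involution $\iota$ must then fix some $P_i$, which contradicts Lemma \ref{stokes}.

A nonzero $H$-invariant ideal spans an invariant integrable distribution $\mathcal F$. The distribution $\mathcal F^\perp$ is integrable, being defined by closed $1$-forms. So is $\mathcal F+\mathcal F^\perp$, because the ideal preserves $\mathcal F^\perp$. Proposition \ref{iso} gives $\mathcal F\cap\mathcal F^\perp=0$, and the first assertion gives $\mathcal F^\perp=0$.
\end{proof}

By the cocycle identity, distinct simple ideals of $\g$ are $\om$-orthogonal. Lemma \ref{ideal} thus shows that a nonempty finite $H$-invariant family of simple ideals has only one member, and that this member is transitive.

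\subsection*{The infinite-dimensional case}
We use Cartan's classification (\cite{GQS}, \cite{Sh}). An infinite-dimensional primitive closed Lie algebra of real formal vector fields has a simple closed derived algebra $\s$, which is contained in every nonzero closed ideal. The algebra $\s$ consists of all formal fields, or of all divergence-free, Hamiltonian or contact formal fields, over $\R$ or $\mathbb C$.

Let $\s=\s^{-\mu}\supset\dots\supset\s^0\supset\s^1\supset\cdots$ be its standard filtration. Here $\s^0$ is the isotropy, and $\mu=2$ in the contact case and $\mu=1$ otherwise. If $Z\in\s$ has leading term of degree $-i<0$, integration in one variable shows that
\begin{equation}\label{onto}
[Z,\s^{k+i}]+\s^{k+1}=\s^k\qquad(k\geq0).
\end{equation}
In particular, $\s^0$ is the only maximal open subalgebra of $\s$.

Assume that $\dim\g=\infty$. Choose a maximal proper subalgebra containing $\g_0$, and let $\mathfrak i$ be the largest ideal of $\g$ inside it. By Proposition \ref{alg}(b), $\mathfrak i$ has finitely many conjugates under $H$. Their intersection is not transitive, so it is zero. Thus $\g$ is a subdirect product of finitely many isomorphic primitive algebras, necessarily of infinite dimension. Their simple derived algebras are ideals of $\g$ permuted by $H$. So there is only one of them, $\s$, and it is transitive. Put $\s_0=\s\cap\g_0\subset\s^0$.

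The subalgebra $\s^0$ defines an invariant foliation $\mathcal F$. By Proposition \ref{iso}, $\mathcal F^\perp\not\subset\mathcal F$. So there is $Z\in\s$, with leading term of degree $-i<0$, such that $\om(Z,\s^0)=0$. For $Y\in\s_0$ and $W\in\s$, the cocycle identity gives
$$\om([Z,Y],W)=\om(Z,[Y,W]).$$
Since $\s_0$ is open, descending induction with \eqref{onto} yields $\s^{\mu-i}\subset\s_0$.

Suppose that $\mu=2$ and $i=1$. The same identity gives $\om(\s^0,\s^{-1})=0$. The cocycle identity then shows that $\s_0/\s^1$ contains the perfect ideal $\mathfrak{sp}$ of $\s^0/\s^1=\mathfrak{csp}$. In the contact case $\g=\s$, so $\g_0$ acts trivially on $\s^0/\s_0$. By Proposition \ref{alg}(b), this space is zero.

In all cases, therefore, $\s_0=\s^0$, and $\s$ acts in the standard way. Since it preserves $\om$, it is Hamiltonian. The real case is excluded by Proposition \ref{alg}(a). In the complex case we obtain a complex structure $\pm J$ on $\G$ which preserves $E^s$ and $E^u$, and for which $\om(J\cdot,\cdot)$ is a closed $2$-form. Then $S^d$ is almost complex. Since we have excluded $d=2$, we have $d=6$ (\cite{BS}).

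The form $\om$ identifies $J|E^u$ with the transpose of $J|E^s$. The pairing of the stable and unstable components of vectors tangent to $S_o\M$ is definite. As $d/2$ is odd, it follows that $J|E^s$ and $J|E^u$ induce opposite orientations on $S_o\M$. The flip exchanges $E^s$ and $E^u$ and reverses the orientation of this sphere. Hence $\iota_*J=J$, which contradicts Lemma \ref{stokes}.

\subsection*{The finite-dimensional case}
Suppose that $\g$ is not semisimple. It then has a nonzero abelian characteristic ideal, which is transitive by Lemma \ref{ideal}. This ideal defines an invariant flat torsion-free symplectic connection, which extends to $\G$. The developing map conjugates $\gamma$ to an affine map with a fixed point. So $\om$ has a $\gamma$-invariant primitive $\beta$ on $\G$. On $S\M$, write $\tau-\beta=df$. The function $f$ grows at unit speed along geodesics, and $f\circ\gamma-f$ is constant. This constant is positive on the axis of $\gamma$ and negative on the reversed axis, a contradiction.

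So $\g$ is semisimple, hence simple. The formal neighborhood of $z_*$ is then that of an element $\lambda$ in its adjoint orbit $\mathcal O$, with the Kirillov form, and $H$ preserves $\pm\lambda$. By the Jacobson--Morozov theorem, the nilpotent part of $\lambda$ is tangent to $\mathcal O$ at $\lambda$. It is preserved by $H$ up to sign, so it vanishes by Proposition \ref{alg}(b).

Write $\lambda=\lambda_h+\lambda_e$, the sum of its hyperbolic and elliptic parts. If $n=3$, a nonzero $\ad\lambda_e$ would give the conformal structures that we have excluded. If $n\geq4$, extend the closed invariant $2$-form defined by $\lambda_h$. It corresponds to the $H$-invariant endomorphism $A=(\ad\lambda)^{-1}\ad\lambda_h$. By Lemma \ref{stokes}, $\lambda$ is either elliptic or hyperbolic.

Suppose that $\lambda$ is elliptic. Extend the Killing metric and the canonical connection of $\mathcal O$. The torsion, the curvature, the metric and $\om$ are parallel, so there is a developing map $\G\to\mathcal O$ preserving all of them. The spaces $E^s,E^u$ are null, so the signature is $(d,d)$. By \cite{Mo}, $\mathcal O$ retracts onto the orbit of $\lambda$ under a maximal compact subgroup. This is a simply connected compact symplectic manifold of dimension $d$. So $d$ is even, and $H^d(\mathcal O;\R)$ is spanned by $\om^{d/2}$, which vanishes on $S_o\M$. But a maximal negative subbundle of $T\mathcal O$ pulls back to a bundle isomorphic to $E^s$, whose Euler class on $S_o\M$ is not zero. This is a contradiction.

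So $\lambda$ is hyperbolic. The positive and negative eigenspaces of $\ad\lambda$ extend to two smooth transverse Lagrangian foliations $\D^\pm$ of $\G$, both preserved by $\gamma^2$. Suppose that $\D^+$ meets both $E^s$ and $E^u$ nontrivially. Take an arc $F\times\{\gamma^-\}$ through $p$ tangent to $\D^+\cap E^u$. The leaf of $\D^+\cap E^s$ through $p$ is invariant under $\gamma^2$. So it contains a path $(\gamma^+,\eta_s)$ starting at $p$, such that $\eta_s$ approaches $F$ without meeting it.

Each plaque of $\D^+$ is locally the product of its stable and unstable leaves. By subdivision, the rectangles $F\times\eta_{[0,s]}$ lie in one leaf of $\D^+$, so they have zero area. By \eqref{area}, $(\xi|\eta_s)-(\xi'|\eta_s)$ is bounded for $\xi,\xi'\in F$. This is false as $\eta_s$ approaches $F$.

Hence $\{\D^+,\D^-\}=\{E^s,E^u\}$, and the Anosov splitting is $C^\infty$. By \cite{BFL}, the geodesic flow is smoothly conjugate to that of a locally symmetric space. By \cite{BCG}, with \cite{R} in the Cayley case, $M$ is locally symmetric. This proves Theorem B, and with it Theorem A. \qed

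\end{document}
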